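\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\bO}{\mathbb O}
\newcommand{\M}{\mathsf M}
\newcommand{\tH}{\widetilde H}
\newcommand{\vp}{\varpi}
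\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}

\title{Shalika germs for unramified unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all Shalika germs of unramified unitary groups over $p$-adic fields, in every rank and every residue characteristic. They are rational functions of the residue cardinality that depend only on discrete invariants. The link with the general linear group is a Jacquet--Rallis fundamental lemma at parahoric level.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a formula for the Shalika germs of unramified unitary groups, stated below as Theorem \ref{germs}. It covers every nilpotent orbit and every regular semisimple element, including the wildly ramified ones. We begin with the background.

\subsection{Motivation}
On the Lie algebra of a reductive $p$-adic group, regular semisimple orbital integrals have an expansion near the origin in terms of nilpotent ones \cite{HC}:
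\begin{equation}\label{shalika}
\Orb(\gamma,\phi)=\sum_{\bO}\Gamma_{\bO}(\gamma)\mu_{\bO}(\phi),\qquad
\Gamma_\bO(a^2\gamma)=|a|^{-\dim\bO}\Gamma_\bO(\gamma).
\end{equation}
The germs $\Gamma_\bO$ govern the singularities of characters and of the geometric side of the trace formula. Computing them is an old open problem.

For tame elements of $\GL_n$, Waldspurger \cite{W1} found an algorithm. Kivinen and Tsai \cite{KT} turned it into closed formulas using the elliptic Hall algebra, and they note that their construction is specific to $\GL_n$ and its inner forms. For symplectic and orthogonal groups the germs involve point counts of hyperelliptic curves \cite{Ha2}, and the same happens for ramified unitary groups \cite{Ts}. No elementary formula can be expected in those cases.

This leaves the unramified unitary groups. Explicit results exist in small rank \cite{Ro} and for subregular germs \cite{Ha1}. For large $p$, the behaviour of the relevant distributions under endoscopy is described in \cite{W2,KV}. Recently, Cai and Cui \cite{CC} expressed stable orbital integrals on unitary groups through zeta values of orders, extending a theorem of Yun \cite{Yu}. We know of no earlier formula for the germs in general rank.

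\subsection{The local setting and the main results}
Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\cO$, uniformizer $\vp$ and residue field $\F_q$. Let $E/F$ be the unramified quadratic extension, and put $\eta(a)=(-1)^{\val a}$. For a Hermitian space $V$, the space $\Herm(V)$ of self-adjoint operators is a scalar multiple of the Lie algebra of $U(V)$.

Fix a monic separable $f\in\cO[y]$ of degree $n$ with $f\equiv y^n \bmod \vp$. Put
\[
R=\cO[y]/(f),\qquad L=F[y]/(f)=\prod_{i\in I}L_i,
\]
and let $\gamma$ be the image of $y$. For $\beta\in L^\times$, let $V_\beta$ be $L\otimes_FE$ with the Hermitian form $\mathrm{Tr}(\beta a\bar b/f'(\gamma))$. After scaling by an even power of $\vp$, every regular semisimple element of every $\Herm(V)$ has the form $\gamma\in\Herm(V_\beta)$.

Let $d_i$ be the residue degree of $L_i$, and split $I=I_{\rm odd}\sqcup I_{\rm ev}$ by its parity. The centralizer of $\gamma$ is the product of its maximal compact subgroup, to which we give volume one, and a group $\Pi\cong\Z^{I_{\rm ev}}$.

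A \emph{vertex lattice} is an $\cO_E$-lattice with $\vp\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. Let $\mathcal L$ be the set of $\gamma$-stable vertex lattices in $V_\beta$. For $\Lambda\in\mathcal L$, let $\lambda^+$ and $\lambda^-$ be the Jordan types of $\gamma$ on $\Lambda/\vp\Lambda^\vee$ and on $\Lambda^\vee/\Lambda$. Let $\tH_\lambda[X;q]$ be the modified Hall--Littlewood functions, and set
\[
\Psi^U(f,\beta)=\sum_{\Lambda\in\mathcal L/\Pi}\tH_{\lambda^+}[X;-q]\,\tH_{\lambda^-}[Y;-q].
\]
Fix a vertex lattice with stabilizer $K$. Let $\phi_{\lambda^+,\lambda^-}$ be the characteristic function of the operators that preserve it and have nilpotent reductions of types $\lambda^\pm$. The coefficient of $\tH_{\lambda^+}\tH_{\lambda^-}$ in $\Psi^U$ is then $\Orb(\gamma,\phi_{\lambda^+,\lambda^-})/\mathrm{vol}(K)$.

On the linear side, sum over the $R$-lattices $M\subset L$ that contain $R$:
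\[
\Psi(f)=\sum_{M\supset R}t^{\len M/R}\,\tH_{\lambda(M/\vp M)}[X;q],\qquad
\Psi^\circ(f)=\lim_{t\to-1}\ \prod_{i\in I_{\rm ev}}(1-t^{d_i})\,\Psi(f).
\]
Here $\lambda(\cdot)$ is the Jordan type of $\gamma$. The series $\Psi(f)$ is a rational function of $t$, and Proposition \ref{recursion} computes it by a finite recursion on Newton polygons.

For $S\subset I$, write $f=f_Sf^S$, where $f_S$ is the product of the irreducible factors indexed by $S$. Let $\beta_S$ be the corresponding component of $\beta$. We write $g[X+\epsilon Y]$ for the substitution $p_k\mapsto p_k[X]+(-1)^kp_k[Y]$.

\begin{Thm}\label{orbital}
For all $f$ and $\beta$,
\begin{equation}\label{main}
\Psi^U(f,\beta)=\sum_{S\subset I_{\rm odd}}\frac{\eta(\Nm\beta_S)}{|\Res(f_S,f^S)|}\;\Psi^\circ(f^S)[X+Y]\;\Psi^\circ(f_S)[X+\epsilon Y].
\end{equation}
\end{Thm}

A nilpotent orbit $\bO$ determines a splitting $\lambda=\lambda^+\cup\lambda^-$ of its Jordan type; see Section \ref{s:nil}. Put $\phi_\bO=\phi_{\lambda^+,\lambda^-}$, and normalize the measure on $\bO$ by $\mu_\bO(\phi_\bO)=\mathrm{vol}(K)$. Let $\nabla$ be the operator of \S\ref{ss:operators}, taken at $t=-1$.

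\begin{Thm}\label{germs}
In each term of \eqref{main}, replace $\Psi^\circ(f^S)\otimes\Psi^\circ(f_S)$ by its component in the generalized eigenspace of $\nabla^2\otimes\nabla^2$ with eigenvalue $q^{\dim\bO-n(n-1)}$. Then $\Gamma_\bO(\gamma)$ is the coefficient of $\tH_{\lambda^+}[X;-q]\tH_{\lambda^-}[Y;-q]$ in the resulting sum.

In particular, $\Gamma_\bO(\gamma)$ is the value at $q$ of a rational function that depends only on discrete data. These data are $\bO$, the signs $\eta(\Nm\beta_i)$, the valuations of the resultants, and the Newton polygons and residue degrees met in the recursion.
\end{Thm}

\begin{Rem}
For $f=(y-\vp)(y-\vp^2)$, the recursion gives $(1-t+qt^2)/(1-t)^2$ as the coefficient of $X_1^2$ in $\Psi(f)$. So \eqref{main} counts $\frac{q+2}2\pm\frac q2$ stable self-dual lattices for $\beta=1$ and $\beta=\vp$. These are the numbers of self-dual vertices in the two kinds of ball of radius one in the tree of $U(2)$.
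\end{Rem}

\subsection{Outline of the proof}
Our two main steps are taken from Leslie's proof of the endoscopic fundamental lemma for unitary Friedberg--Jacquet periods \cite{Les}.

The first is to view unitary orbital integrals as limits of Jacquet--Rallis orbital integrals, following Xiao \cite{Xi}. The problem then becomes one of finding enough explicit transfers. Ours are given by the following fundamental lemma.

\begin{Thm}\label{FL}
For all $f$ and $\beta$,
\begin{multline*}
\sum_{\Lambda\in\mathcal L,\ 1\in\Lambda}\tH_{\lambda^+}[X;-q]\,\tH_{\lambda^-}[Y;-q]\\
=\sum_{\substack{R\subset M'\subset M\subset\beta^{-1}R\\ \vp M\subset M'}}(-1)^{\len M'/R}\,\tH_{\lambda(M'/\vp M)}[X;q]\,\tH_{\lambda(M/M')}[Y;q],
\end{multline*}
where $M$ and $M'$ are $R$-lattices in $L$.
\end{Thm}

Thus Jacquet--Rallis transfer realizes Ennola duality on Green functions. For these $f$, the extraction of the coefficient of $X_1^aY_1^b$ gives an identity for the characteristic functions of maximal parahorics, of the kind proved by Z.~Zhang \cite{ZZ}. Part \ref{part1} proves Theorem \ref{FL} and reduces the other two theorems to it and to the recursion.

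The second step is to rewrite a lattice count on a Lie algebra as an orbital integral of an element of the full spherical Hecke algebra. One pushes the count forward along a contraction (product) map, and the Satake transform of the result is known. Part \ref{part2} proves the recursion in this way.

That part also draws on He's Newton decomposition \cite{He} and on the skein-theoretic pictures of the elliptic Hall algebra in \cite{MS,GN}. Formulas of the shape of Proposition \ref{recursion} were conjectured by Cherednik \cite{Ch} and anticipated in \cite{KT}. Lattice counts on plane curves are also studied in \cite{Ob}. For us the proposition is a tool, and we claim no priority for it. We prove it because we need it with flags and in mixed characteristic.

\subsection{Preliminaries}

\subsubsection{Symmetric functions}\label{ss:operators}
Let $\Sym$ be the ring of symmetric functions, with the Hall pairing $\langle\,,\rangle$ and the usual plethystic notation. Put $\Exp[X]=\sum_kh_k[X]$.

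For a finite module $N$, let $\Fl(N)$ be the series whose coefficient of $X^\alpha$ counts the chains of submodules with successive quotients of orders $q^{\alpha_1},q^{\alpha_2},\dots$. If $N$ has type $\lambda$ over a discrete valuation ring with residue field $\F_q$, then
\begin{equation}\label{green}
\Fl(N)=\tH_\lambda[X;q]=\sum_\mu z_\mu^{-1}Q^\lambda_\mu(q)\,p_\mu,
\end{equation}
where the $Q_\mu^\lambda$ are the Green polynomials \cite[III.7]{Mac}.

Put
\[
t_1=(qt)^{-1},\qquad t_2=t,\qquad \M=(1-t_1)(1-t_2),\qquad \kappa=\M/(1-q^{-1}).
\]
Let $D_dg$ be the coefficient of $z^d$ in $\Exp[zX]\,g[X-\M/z]$.

The \emph{slope} of $(a,b)\in\Z_{>0}\times\Z$ is $b/a$. Two primitive vectors $\by,\bz$ in this set form an \emph{elementary pair} if $\by$ has the greater slope and $\by+\bz=k(a,b)$, where $(a,b)$ is primitive and $k=|\det(\by,\bz)|$. Every vector with first coordinate at least $2$ is the sum of an elementary pair.

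For primitive $(a,b)$, there are ring homomorphisms $\Theta_{a,b}:\Sym\to\mathrm{End}(\Sym)$ determined by
\begin{equation}\label{theta}
\Theta_{1,d}(p_1)=D_d,\qquad
[\Theta_\by(p_1),\Theta_\bz(p_1)]=\frac{\M}{1-q}\,\Theta_{a,b}\big(h_k[(1-q)X]\big)
\end{equation}
for all elementary pairs. They come from the Fock representation of the elliptic Hall algebra, which is recalled in \S\ref{ss:EHA}.

Set $\nabla g=\Theta_{1,1}(g)\cdot1$. This is the Bergeron--Garsia operator in the parameters $t_1,t_2$, conjugated by the involution $\omega$ \cite{BGLX}. Its entries in the Schur basis lie in $\Z[t_1,t_2]$, and its eigenvalues are monomials \cite{GHT}.

\subsubsection{Planar orders}
Let $A$ be a complete regular local ring of dimension two with residue field $\F_q$. Fix regular parameters $x,y$ with $p\in xA$. A \emph{planar order} is a reduced ring $R=A/(f)$ of dimension one with $x\nmid f$. Changing $y$ if necessary, we assume that $y\nmid f$. Put
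\[
n=\len R/xR,\qquad m=\len R/yR,\qquad \Psi(R,x)=\sum_{M\supset R}t^{\len M/R}\Fl(M/xM).
\]
Here $M$ runs over the $R$-lattices in $V=R[1/x]$. For $A=\cO[[y]]$ and $x=\vp$, this is $\Psi(f)$.

Each branch of $R$ has a slope $r=\val(y)/\val(x)$. Let $f=\prod f_r$ and $V=\prod V_r$ be the resulting decompositions. Write $r=b/a$ in lowest terms. The invariants $(n,m)$ of $f_r$ have the form $(n_r,m_r)=k_r(a,b)$, and these vectors make up the \emph{polygon} of $R$.

Put $u=y^a/x^b$ and $\xi=x^cy^d$, where $ac+bd=1$. Let $R_r\subset V_r$ be the $A$-algebra generated by $u^{\pm1}$ and $\xi$. It is the ring of the strict transform of $f_r$ in a toric blow-up, so it is a product of planar orders with first parameter $\xi$. Set
\[
\Psi_r=\sum_{M\supset R_r}t^{\log_q|M/R_r|}\Fl(M/\xi M).
\]
This is the product of the series $\Psi(\cdot,\xi)$ of the local factors of $R_r$. In a factor with residue field $\F_{q^d}$, one substitutes $t\mapsto t^d$ and $p_k\mapsto p_{kd}$.

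The usual count of lattice points under a Newton polygon gives
\begin{equation}\label{delta}
\delta:=\len\Big(\prod_r R_r\Big)\Big/R=\sum_r\frac{n_rm_r-n_r-m_r+k_r}2+\sum_{r<r'}n_{r'}m_r .
\end{equation}

\begin{Prop}\label{recursion}
If the slopes of $R$ are $r_1<\dots<r_l$, with $r_j=b_j/a_j$, then
\[
\Psi(R,x)=(qt)^\delta\;\Theta_{b_1,a_1}(\Psi_{r_1})\cdots\Theta_{b_l,a_l}(\Psi_{r_l})\cdot1 .
\]
\end{Prop}

If $\delta=0$, then $R$ is regular and $\Psi(R,x)=h_n/(1-t)$. Otherwise the colength of $R$ in its normalization drops. So the recursion terminates.

\subsubsection{Enlarging the residue field}\label{ss:enlarge}
The counts in this paper enumerate submodules or flags in a module of finite length, subject to stability, Jordan type or duality conditions. They count points of schemes of finite type over $\F_q$, or of their perfections \cite{Zhu}.

After an unramified base change of degree $e$, such a count has the form $\sum_j\pm\alpha_j^e$ with $\alpha_j\neq0$. Here $e$ is taken odd if a Hermitian form is involved. Hence a polynomial identity between such counts and $q^e$ that holds for all large $e$, or for all large odd $e$, also holds for $e=1$.

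\part{The unitary group and reduction}\label{part1}

\section{Nilpotent orbits and the initial reduction}\label{s:nil}

In this section we deduce Theorem \ref{germs} from Theorem \ref{orbital} and Proposition \ref{recursion}.

Let $N\in\Herm(V)$ be nilpotent of type $\lambda$, and let $h$ be the form on $V$. The space
\[
W_j=\ker N^j/(\ker N^{j-1}+N\ker N^{j+1})
\]
carries the non-degenerate Hermitian form $h(N^{j-1}\cdot,\cdot)$. The orbit $\bO$ of $N$ is determined by $\lambda$ and the parities of the numbers $\val\det W_j$.

Let $\lambda^-$ have one part $j$ for each odd parity, and let $\lambda^+$ consist of the remaining parts of $\lambda$. Take an orthogonal sum of Jordan blocks whose forms have antidiagonal entries $1$ for the parts of $\lambda^+$ and $\vp$ for those of $\lambda^-$. This gives an element of $\bO$ in the support of $\phi_\bO$, so $\mu_\bO(\phi_\bO)>0$.

The next lemma is a case of the triangularity of Barbasch and Moy \cite{BM}, proved here for all $p$.

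\begin{Lem}\label{triangular}
The function $\phi_\bO$ vanishes on every nilpotent orbit $\bO'\ne\bO$ with $\dim\bO'\le\dim\bO$.
\end{Lem}

\begin{proof}
Let $N$ be nilpotent with $\phi_\bO(N)\neq0$. Let $\bar N$ be its reduction on $\Lambda/\vp\Lambda^\vee\oplus\Lambda^\vee/\Lambda$. The reduction of $\ker N^j$ has the same dimension as $\ker N^j$ and lies in $\ker\bar N^j$. So the type of $N$ dominates $\lambda$. If it differs from $\lambda$, the orbit of $N$ has larger dimension than $\bO$.

Suppose that the type is $\lambda$. Then the generators of the Jordan blocks of $\bar N$ of size $j$ lift to $\ker N^j\cap\Lambda$ and to $\ker N^j\cap\Lambda^\vee$. The lifts generate a Jordan basis for $N$, so they give a basis of $W_j$.

In this basis the Gram matrix has diagonal blocks $G^+$ and $\vp^{-1}G^-$, where $G^\pm$ are invertible over $\cO_E$. Its off-diagonal blocks are integral. Hence $\val\det W_j$ is minus the multiplicity of $j$ in $\lambda^-$, and $N\in\bO$.
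\end{proof}

\begin{Prop}
Theorem \ref{orbital} and Proposition \ref{recursion} imply Theorem \ref{germs}.
\end{Prop}

\begin{proof}
The order $\cO[\vp\gamma]=\cO[\vp(1+\gamma)]$ has the single slope $1$ in the second presentation, and its strict transform is $\cO[\gamma]$. By Proposition \ref{recursion}, replacing $\gamma$ by $\vp\gamma$ therefore applies $(qt)^{n(n-1)/2}\nabla$ to $\Psi(f)$.

Now replace $\gamma$ by $\vp^2\gamma$ in the same Hermitian space. This changes $\beta$ by a norm, and it multiplies $|\Res(f_S,f^S)|^{-1}$ by $q^{2\deg f_S\deg f^S}$. So it applies $q^{n(n-1)}\nabla^2\otimes\nabla^2$ to each term of \eqref{main}.

By \eqref{shalika}, for large $j$ we have
\[
\Orb(\vp^{2j}\gamma,\phi_\bO)=\sum_{\bO'}\Gamma_{\bO'}(\gamma)\,q^{j\dim\bO'}\mu_{\bO'}(\phi_\bO).
\]
By Lemma \ref{triangular}, the coefficient of $q^{j\dim\bO}$ is $\Gamma_\bO(\gamma)\mathrm{vol}(K)$. Comparing the two descriptions of this sequence gives the formula.

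For the last assertion, the recursion produces a rational function of $(q,t)$ that depends only on the listed data. Its denominator is a product of monomials and of factors $1-t_1^j$, $1-t_2^j$ and $1-q^j$. Its Laurent coefficients at $t=-1$ are therefore rational functions of $q$, regular for $q>1$. The same holds for the spectral projections of $\nabla^2\otimes\nabla^2$, whose eigenvalues are powers of $q$.
\end{proof}

\begin{Rem}
Since $\nabla$ is invertible, the expansion in the proof is valid for all $j\geq0$. So \eqref{shalika} holds for each $\phi_{\lambda^+,\lambda^-}$ at every topologically nilpotent regular semisimple element. For large $p$ this is a case of DeBacker's homogeneity theorem \cite{DB}.
\end{Rem}

\section{A fundamental lemma at parahoric level}

We prove Theorem \ref{FL}. The method is to transfer functions supported on residually regular elements and then apply a Fourier transform. It was used for endoscopic transfer in \cite{W2,KV}.

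\subsection{Jacquet--Rallis transfer}
In this section $f\in\cO[y]$ is any monic separable polynomial of degree $n$. Fix $a+b=n$. Let $\phi$ be a class function on $\Herm_a(\F_q)\times\Herm_b(\F_q)$, and let $\phi'$ be one on $\mathfrak{gl}_a(\F_q)\times\mathfrak{gl}_b(\F_q)$. Put
\begin{align*}
J(\phi)&=\sum_\Lambda\phi(\gamma|_{\Lambda/\vp\Lambda^\vee},\gamma|_{\Lambda^\vee/\Lambda}),\\
J'(\phi')&=\sum_{M'\subset M}(-1)^{\len M'/R}\phi'(\gamma|_{M'/\vp M},\gamma|_{M/M'}).
\end{align*}
The sums run over the same lattices as in Theorem \ref{FL}, restricted by $\len_{\cO_E}\Lambda^\vee/\Lambda=\len_\cO M/M'=b$.

These are Jacquet--Rallis orbital integrals. The first is taken at $(\gamma,1)\in\Herm(V_\beta)\times V_\beta$. The second is taken at the matching triple $(\gamma,1,\mathrm{Tr}(\beta\,\cdot/f'(\gamma)))$, and its sign is the transfer factor. The test functions are the inflations of $\phi$ and $\phi'$ to parahoric lattices, tensored with characteristic functions of lattices in the vector variables.

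We use two known results.
\begin{enumerate}
\item[(a)] If two test functions are Jacquet--Rallis transfers, then so are their Fourier transforms in the matrix variable, up to a non-zero constant \cite[Theorem 4.17]{Zh}.
\item[(b)] Let $\mathfrak t$ be the Lie algebra of a maximal torus in a finite general linear or unitary group, in any characteristic. Then Deligne--Lusztig induction $\mathcal R$ from functions on $\mathfrak t$ commutes with the Fourier transform, up to a non-zero constant \cite{Let}.
\end{enumerate}
Use an additive character of conductor $\vp\cO$ in (a). Then the transform of an inflated function is a constant multiple of the inflation of its finite Fourier transform.

For a partition $\mu$ of $a$, the algebra $\mathfrak t_\mu=\prod_i\F_{q^{\mu_i}}$ is a Cartan subspace of both $\mathfrak{gl}_a$ and $\Herm_a$. Write $\mathcal R'$ and $\mathcal R$ for the two inductions. Their values are as follows.
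\begin{itemize}
\item At a regular semisimple element, both $\mathcal R'\theta$ and $\mathcal R\theta$ equal the sum of $\theta$ over the elements of $\mathfrak t_\mu$ with the same characteristic polynomial.
\item At a nilpotent element of type $\lambda$, they equal $\theta(0)Q^\lambda_\mu(q)$ and $\theta(0)Q^\lambda_\mu(-q)$ respectively. The second value is Ennola duality \cite{Ka}.
\end{itemize}

\subsection{Residually regular elements}
\begin{Lem}\label{regular}
Suppose that $f$ is separable modulo $\vp$. Suppose that $\phi$ and $\phi'$ agree on pairs of regular semisimple elements with the same characteristic polynomials. Then $J(\phi)=J'(\phi')$.
\end{Lem}

\begin{proof}
The order $R$ is a product of unramified rings of integers $\cO_i$, and all the lattices are products. A term in either sum determines the set $B$ of factors that contribute to $\Lambda^\vee/\Lambda$, or to $M/M'$. It suffices to compare the two counts for each $B$.

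Put $c_i=\val\beta_i-1$ for $i\in B$, and $c_i=\val\beta_i$ otherwise. The $i$-th factor of the linear count is $\sum_{e=0}^{c_i}(-1)^{d_ie}$. For odd $d_i$, the $i$-th factor of the unitary count is the number of $e\geq0$ with $2e=c_i$. For even $d_i$, it is the number of $e,e'\geq0$ with $e+e'=c_i$. In both cases the two factors agree.
\end{proof}

\subsection{Proof of Theorem \ref{FL}}
By \S\ref{ss:enlarge}, we may assume that $q$ is large in terms of $n$. Fix partitions $\mu$ of $a$ and $\nu$ of $b$, and put $\mathfrak t=\mathfrak t_\mu\times\mathfrak t_\nu$. Choose $X_0\in\mathfrak t$ whose characteristic polynomial, of degree $n$, is separable.

The inductions of the delta function at $X_0$ are the characteristic functions of the classes of $X_0$. By Lemma \ref{regular}, the corresponding test functions are transfers. Here the function on the Hermitian space with no vertex lattice of type $b$ is zero. Let $\theta$ be the character of $\mathfrak t$ dual to $X_0$. By (a) and (b), there is a constant $c$ such that
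\[
J(\mathcal R\theta)=c\,J'(\mathcal R'\theta)\qquad\text{for all $f$ and $\beta$.}
\]

We claim that $c=1$. On the regular elements of $\mathfrak t$, the function $\mathcal R\theta$ is a sum of at most $n!$ distinct characters. Such a sum has mean square at least $1$ and is bounded by $n!$. The proportion of elements of $\mathfrak t$ with inseparable characteristic polynomial is $O(1/q)$. So $\mathcal R\theta(Y)\neq0$ for some $Y=(Y^+,Y^-)$ with separable characteristic polynomial.

Let $f$ lift that polynomial. Take $\val\beta_i=1$ on the factors belonging to $Y^-$, and $\val\beta_i=0$ on the others. By the proof of Lemma \ref{regular}, both $J(\mathcal R\theta)$ and $J'(\mathcal R'\theta)$ then equal $\mathcal R\theta(Y)$. Hence $c=1$.

Finally, take $f\equiv y^n\bmod\vp$. All the reductions are then nilpotent. By \eqref{green}, the identity $J(\mathcal R\theta)=J'(\mathcal R'\theta)$ says that the coefficients of $p_\mu[X]p_\nu[Y]$ on the two sides of Theorem \ref{FL} agree.\qed

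\section{Limits of orbital integrals and the second reduction}

We now let the vectors tend to zero, as in \cite{Xi} and \cite[\S4]{Les}. For two lattices, write $[M:N]$ for their relative length.

\begin{Prop}
Theorem \ref{FL} implies Theorem \ref{orbital}.
\end{Prop}

\begin{proof}
Apply Theorem \ref{FL} to $\beta^{(j)}=\vp^{2j}\beta$. Divide by $c_j=\prod_{i\in I_{\rm ev}}\val_{L_i}(\beta^{(j)})$, and let $j\to\infty$.

\emph{The unitary side.} Multiplication by $\vp^j$ is an isometry $V_{\beta^{(j)}}\to V_\beta$. So each $\Lambda\in\mathcal L/\Pi$ is counted $\#\{\pi\in\Pi:\pi\vp^j\in\Lambda\}$ times. Since $\Lambda$ lies between two lattices that are products over $I$, this number is $c_j(1+o(1))$. The limit is therefore $\Psi^U(f,\beta)$.

\emph{The linear side.} Let $\mathcal X$ be the set of pairs of $R$-lattices with $\vp M\subset M'\subset M$. Let $\Pi'\subset L^\times$ be generated by uniformizers of the $L_i$. Then $\mathcal X/\Pi'$ is finite. Put $M^\natural=\{a\in L:aM\subset R\}$ and
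\[
w(M,M')=(-1)^{[M':R]}\Fl(M'/\vp M)[X]\,\Fl(M/M')[Y].
\]
Give $\cO_L^\times$ volume one. The right side of Theorem \ref{FL} is then
\[
\sum_{\mathcal X/\Pi'}w(M,M')\int_{L^\times}\mathbf 1_{M'}(a)\,\mathbf 1_{M^\natural}(\beta^{(j)}/a)\,\eta(\Nm a)\,d^\times a .
\]

For $\varphi\in C_c^\infty(L_i)$, put $Z(\varphi,t)=\int\varphi(a)t^{\val\Nm a}d^\times a$. This is a Laurent polynomial divided by $1-t^{d_i}$. The same unfolding thus shows that the limit defining $\Psi^\circ$ exists. For $\Phi\in C_c^\infty(L_i^2)$ and small $b$, the integral $\int\Phi(a,b/a)\eta(\Nm a)d^\times a$ equals
\[
\begin{cases}
Z(\Phi(\cdot,0),-1)+\eta(\Nm b)\,Z(\Phi(0,\cdot),-1)&\text{if $d_i$ is odd},\\[2pt]
\val_{L_i}(b)\cdot\big[(1-t^{d_i})Z(\Phi(\cdot,0),t)\big]_{t=-1}+O(1)&\text{if $d_i$ is even}.
\end{cases}
\]

Apply this in every variable. The limit becomes a sum over $S\subset I_{\rm odd}$, where $S$ records the places at which the second term is chosen.

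Fix $S$. Write $L=L'\times L''$, where $L''=\prod_{i\in S}L_i$, and let $R'$ and $R''$ be the images of $R$. Then $R\cap L'=f_S(\gamma)R'$ and $R\cap L''=f^S(\gamma)R''$. For a lattice $M$, put $M_1=M\cap L'$, and let $M_2$ be its projection to $L''$. Folding the integral back into a sum shows that the term for $S$ is
\begin{equation}\label{term}
\eta(\Nm\beta_S)\lim_{t\to-1}\prod_{i\in I_{\rm ev}}(1-t^{d_i})\sum(-t)^{[M_1':R']+[f^S(\gamma)R'':M_2]}\,w(M,M').
\end{equation}
The sum is over the pairs in $\mathcal X$ with $M'_1\supset R'$ and $M_2\subset f^S(\gamma)R''$. We have multiplied the contribution of each $\Pi'$-orbit by a power of $-t$, which does not affect the limit.

Both $[R':f_S(\gamma)R']$ and $[R'':f^S(\gamma)R'']$ equal $\val\Res(f_S,f^S)$. Hence
\[
[M':R]\equiv[M_1':R']+[f^S(\gamma)R'':M_2]+[M_2:M_2']\pmod 2 .
\]

Now expand the two factors $\Fl$ in monomials. The sum in \eqref{term} becomes a sum over $\gamma$-stable periodic lattice chains in $L$. Such a chain induces chains in $L'$ and in $L''$.

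Conversely, fix the two induced chains, and let $\mathfrak n\subset\mathrm{Hom}(L'',L')$ be the lattice of maps that preserve them. The chains in $L$ that induce them correspond to the classes $\psi\bmod\mathfrak n$ with $\gamma\psi-\psi\gamma\in\mathfrak n$. There are $|\Res(f_S,f^S)|^{-1}$ such classes.

The sum therefore factors. The chains in $L'$ contribute $\Psi(f^S)[X+Y]$. For those in $L''$, divide by $f^S(\gamma)$ and pass to dual lattices, using that $R''$ is self-dual. With the sign $(-1)^{[M_2:M_2']}$, they contribute $\Psi(f_S)[X+\epsilon Y]$. This gives \eqref{main}.
\end{proof}

It remains to prove Proposition \ref{recursion}.

\part{The Hecke algebra and the linear computation}\label{part2}

In this part, algebras are defined over $\mathbb Q(v,t)$, with $q=v^2$. An identity over this field can be specialized to all but finitely many prime powers $q$.

\section{Orbital integrals on the affine Hecke algebra}

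\subsection{A skein algebra}
Let $H_n$ be the Hecke algebra of the group of bijections $w$ of $\Z$ with $w(i+n)=w(i)+n$. It has the basis $T_w$. It is generated by $\rho:i\mapsto i+1$ and by elements $T_i$ with $(T_i-q)(T_i+1)=0$. Let $H_n^f$ be the subalgebra generated by $T_1,\dots,T_{n-1}$. Put
\[
\sigma_i=v^{-1}T_i,\qquad e_i=\frac{1+T_i}{1+q},\qquad h^{(i)}=\rho^{-i}h\rho^i.
\]
Let $\cC_n$ be the quotient of $H_n$ by $[H_n^f,H_n]$ and by the relations
\begin{equation}\label{three}
(1+q^{-1})\,h^{(i)}=t_1h^{(i-1)}+t_2h^{(i+1)}\qquad(h\in e_iH_ne_i,\ n\geq2).
\end{equation}
The centre of $H_n$ acts on $\cC_n$.

Let $\Sigma=\mathbb R^2/\Z^2$, with coordinates $(s,\theta)$. A \emph{closed braid} is a link in $(\Sigma\setminus\{0\})\times[0,1]$ transverse to the levels of $\theta$. Cutting along $\theta=0$ identifies $H_n/[H_n^f,H_n]$ with the span of the closed braids on $n$ strands, modulo isotopy and the relation $\sigma-\sigma^{-1}=v-v^{-1}$. A line of slope $r$ is given by $s+r\theta=\text{const}$. The crossing $\sigma$ has the strand of greater slope on top.

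In this picture, passing from $h$ to $h^{(i)}$ moves the puncture past $i$ strands. So \eqref{three} compares the three positions of the puncture relative to two strands flanked by idempotents. This relation is supported in a small disc. Hence stacking, with the left factor on top, makes $\cC=\bigoplus\cC_n$ an algebra.

Put $E_d=\rho^d\in\cC_1$. Then $E_{d_1}\cdots E_{d_n}$ is the class of $Z_1^{d_1}\cdots Z_n^{d_n}$, where the $Z_i$ are the Bernstein elements.

Identify $\bigoplus_kH_k^f/[H_k^f,H_k^f]$ with $\Sym$ by sending the parabolic idempotent of type $\alpha$ to $h_\alpha$. Closing braids along a line of slope $r$ that avoids the puncture defines a ring homomorphism $\varphi_r:\Sym\to\cC$. Any simple closed curve in the same class that is transverse to the levels of $\theta$ gives the same map. Indeed, its lifts are disjoint graphs, and a linear homotopy straightens them without meeting the puncture.

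A \emph{straight element} is a product
\[
\varphi_{r_1}(h_{\alpha_1})\cdots\varphi_{r_l}(h_{\alpha_l}),\qquad r_1>\dots>r_l,
\]
where the $\alpha_j$ are partitions. Its \emph{polygon} consists of the vectors $(n_{r_j},m_{r_j})=|\alpha_j|(a_j,b_j)$, where $r_j=b_j/a_j$.

All the crossings between its lines are positive. So it is represented by $v^{-\ell}T_we_P$, where $e_P$ is a parabolic idempotent normalized by $w$, and
\begin{equation}\label{ell}
\ell=\ell(w)=\sum_{r<r'}(n_rm_{r'}-n_{r'}m_r).
\end{equation}
Two straight lines cross at most once, so $\ell(w^j)=j\ell$ for $j\geq0$.

\subsection{Orbital integrals}
Let $H^+_{n,m}$ be spanned by the $T_w$ of degree $m$ with $w(\Z_{\ge1})\subset\Z_{\geq1}$. It is finite-dimensional. Let $\cC^+_{n,m}$ be its quotient by the commutators with $H_n^f$ and by the relations \eqref{three} for
\[
i=1,\qquad h=e_1T_we_1,\qquad w(\Z_{\geq1})\subset\Z_{\geq3}.
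\]

Let $R$ be a planar order with invariants $(n,m)$. A \emph{chain} $C$ is an $R$-lattice $M_0\subset V$ together with a complete flag of subspaces in the $\F_q$-vector space $M_0/xM_0$. We extend it to a decreasing sequence $(M_i)_{i\in\Z}$ by $M_{i+n}=xM_i$.

Two chains have a relative position $\pos(C,C')$, given by the Jordan--H\"older matching of their steps. Relative positions obey the same rules as in a building, since submodules form a modular lattice \cite{Ab}. We regard $T_w$ as the characteristic function of $\pos=w$, and define
\[
\tau_R(h)=\sum_{C:\ 1\in M_0}h(C,yC)\,t^{[M_0:R]}\qquad(h\in H^+_{n,m}).
\]

If $A=\F_q[[x,y]]$, we may sum instead over all chains of $\F_q[[x]]$-lattices. This defines $\tau_R(h)$, as a Laurent series in $t$, for every $h\in H_n$. It is a mirabolic orbital integral on $\GL_n(\F_q((x)))$.

\begin{Lem}
The functional $\tau_R$ factors through $\cC^+_{n,m}$. If $A=\F_q[[x,y]]$, it factors through $\cC_n$.
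\end{Lem}

\begin{proof}
For $1\le i<n$, both $\tau_R(T_ih)$ and $\tau_R(hT_i)$ sum $h(C',yC)t^{[M_0:R]}$ over the pairs of distinct chains $C,C'$ that differ only in position $i$. So they are equal.

Next, $t^i\tau_R(h^{(i)})$ is the sum that defines $\tau_R(h)$, with the condition $1\in M_i$ in place of $1\in M_0$. In the case of $\cC^+_{n,m}$, the hypothesis on $w$ gives $yM_0\subset M_2$. So $M_0$, $M_1$ and $M_2$ are all $R$-lattices, and the shifted chains are allowed.

If $h\in e_iH_ne_i$, then $h(C,yC)$ does not depend on $M_i$. Among the $q+1$ choices of $M_i$, the number that contain $1$ is $\mathbf 1_{M_{i-1}}(1)+q\mathbf 1_{M_{i+1}}(1)$. This gives \eqref{three}.
\end{proof}

\subsection{The values on straight elements}
\begin{Lem}\label{straight}
Let $B=\prod_r\varphi_r(h_{\alpha_r})$ be a straight element on which $\tau_R$ is defined. Then $\tau_R(B)=0$ unless $B$ and $R$ have the same polygon. In that case,
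\[
\tau_R(B)=v^{-\ell}t^\delta\prod_r\langle\Psi_r,h_{\alpha_r}\rangle.
\]
\end{Lem}

\begin{proof}
The number $\tau_R(T_we_P)$ counts the partial chains $C$ of type $P$ with $1\in M_0$ such that $(C,yC)$ has position $w$. Each is counted with weight $t^{[M_0:R]}$.

Given such a $C$, refine the partial chains $y^jC$ to complete chains $C_j$ with $\pos(C_j,C_{j+1})=w$ for all $j\in\Z$. Since lengths add, $\pos(C_j,C_{j'})=w^{j'-j}$. So each strand of the diagram, lifted to $\mathbb R^2$, marks one step in every $C_j$.

Fix a strand, of slope $r$, and let $N_j$ be the larger member of its step in $C_j$. For $|j|\le J$, the chain $C_j$ lies in the distributive lattice generated by $C_{-J}$ and $C_J$. Hence $N_{-J}\cap N_J$ is contained in $N_j$ and maps onto its step. By compactness, $\bigcap_jN_j$ maps onto the step in $C_0$.

An element $e$ of this intersection satisfies $y^{-j}e\in x^{-\lfloor rj\rfloor-c}M_0$ for all $j\in\Z$, where $c$ is a constant. Letting $j\to\pm\infty$ shows that $e\in V_r$.

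Thus every step of slope $r$ is generated by a vector of $V_r$. By completeness, each lattice of $C$ is the sum of its intersections with the $V_r$. In particular, the polygons agree.

Within $V_r$ no strands cross, so $x$ and $y$ simply shift the induced chain. They move it by $a$ and by $b$ passes of the line of slope $r=b/a$. So $u$ fixes the chain, and $\xi$ shifts it by one pass. The chain is therefore an $R_r$-lattice $M^r$ together with a flag of submodules of type $\alpha_r$ in $M^r/\xi M^r$.

Conversely, any such data give a chain in position $w$. Finally, $1\in M_0$ if and only if $M^r\supset R_r$ for all $r$, and then $[M_0:R]=\delta+\sum_r[M^r:R_r]$.
\end{proof}

\begin{Lem}\label{test}
Fix a polygon with positive slopes, and let $q$ be large. As $R$ runs over the quotients of $\F_q[[x,y]]$ with this polygon, the tensors $\bigotimes_r\Psi_r$ span $\bigotimes_r\Sym_{k_r}$. Moreover, the straight elements are linearly independent in $\cC$.
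\end{Lem}

\begin{proof}
For a partition $\mu$ of $k_r$, take
\[
f_r=\prod_i\big((y^a-c_ix^b)^{\mu_i}-g_i\big).
\]
Here the $c_i\in\F_q^\times$ are distinct, and $g_i$ is a monomial of weight $\mu_iab+1$ when $x,y$ have weights $a,b$. The strict transform is regular, so $\Psi_r=\prod_ih_{\mu_i}/(1-t)$. These functions form a basis.

By Lemma \ref{straight}, the straight elements with positive slopes are independent. Multiplication by the central element $\rho^n$ raises all slopes by one, so the general case follows.
\end{proof}

\section{Comparison with the elliptic Hall algebra}

\subsection{A commutator}
For a primitive vector $\by$ of slope $r$, write $E_\by=\varphi_r(p_1)$.

\begin{Prop}\label{commutator}
If $\by,\bz$ is an elementary pair with $\by+\bz=k(a,b)$, then
\begin{equation}\label{comm}
[E_\by,E_\bz]=-\kappa^{-1}v^k\,\varphi_{b/a}\big(h_k[-\M X]\big).
\end{equation}
\end{Prop}

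\begin{proof}
\emph{Step 1: passing to an annulus.} Let $\mathcal P_k$ be spanned by symbols $[h]_i$, linear in $h\in H_k^f$, for $0\le i\le k$. We impose two kinds of relations:
\begin{itemize}
\item $[hh']_i=[h'h]_i$ for $h'\in H_i^f\otimes H_{k-i}^f$;
\item $(1+q^{-1})[h]_i=t_1[h]_{i-1}+t_2[h]_{i+1}$ for $h\in e_iH_k^fe_i$.
\end{itemize}
There is a map $\psi:\mathcal P_k\to\cC$ that closes $h$ in an annulus of slope $b/a$, with the puncture to the right of $i$ strands. The symbols $[h\otimes h']_i$ define a map from $\Sym\otimes\Sym$ to $\bigoplus_k\mathcal P_k$. Its composite with $\psi$ is $g\otimes g'\mapsto\varphi_{b/a}(gg')$.

The curves $\by$ and $\bz$ meet in $k$ points and cut $\Sigma$ into discs. Smoothing all the crossings gives $k$ disjoint curves of slope $b/a$, which bound $k$ annuli. Each annulus contains a crossing, so each contains exactly one.

Number the annuli $0,\dots,k-1$ from left to right, starting with the one that contains the puncture. Switch the crossings from $\sigma$ to $\sigma^{-1}$ in this order. The $j$-th switch contributes $v-v^{-1}$ times a closed Coxeter braid with the puncture to the right of $k-j$ strands. Hence $[E_\by,E_\bz]=\psi(\Omega_k)$, where
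\[
\Omega_k=(v-v^{-1})\sum_{i=1}^k\big[\sigma_1\cdots\sigma_{i-1}\sigma_i^{-1}\cdots\sigma_{k-1}^{-1}\big]_i .
\]

\emph{Step 2: the image of $\Sym\otimes\Sym$ spans $\mathcal P_k$.} By Nakayama's lemma, it suffices to prove this at $v=1$. There the symbols are products of cyclic words $\tr(W)$ in two letters $\mathsf A,\mathsf B$. These letters stand for strands to the left and to the right of the puncture. With $\mathsf C=\mathsf A-t_1\mathsf B$, the relation becomes
\begin{equation}\label{rankone}
\tr(W_1\mathsf CW_2\mathsf C)=-\tr(W_1\mathsf C)\tr(W_2\mathsf C).
\end{equation}
Modulo products, the words of length $k$ are therefore spanned by $\tr\mathsf A^k$ and $\tr\mathsf C\mathsf A^{k-1}$. Also $t_1^k\tr\mathsf B^k\equiv\tr\mathsf A^k-k\tr\mathsf C\mathsf A^{k-1}$. So the elements $\tr\mathsf A^j$ and $\tr\mathsf B^j$ generate, as required.

\emph{Step 3: a family of traces.} Let $H_k^f$ act on the $k$-th tensor power of a space with basis $\mathbf e_1,\dots,\mathbf e_N$. For $c<d$, the generator acts by
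\[
\mathbf e_c\mathbf e_c\mapsto-\mathbf e_c\mathbf e_c,\qquad
\mathbf e_c\mathbf e_d\mapsto v\,\mathbf e_d\mathbf e_c+(q-1)\mathbf e_c\mathbf e_d,\qquad
\mathbf e_d\mathbf e_c\mapsto v\,\mathbf e_c\mathbf e_d .
\]
For diagonal matrices $\mathsf A,\mathsf B$, put $\chi([h]_i)=\tr(h\cdot\mathsf A^{\otimes i}\otimes\mathsf B^{\otimes(k-i)})$. A computation in the plane spanned by $\mathbf e_c\mathbf e_d$ and $\mathbf e_d\mathbf e_c$ shows that $\chi$ respects the relations if
\[
(\mathsf A_c-t_1\mathsf B_c)(\mathsf B_d-t_2\mathsf A_d)=0\qquad\text{for all }c<d.
\]
We take $(\mathsf A_c,\mathsf B_c)=(t_1U_c,U_c)$ on a first block of indices and $(W_c,t_2W_c)$ on a second block. Then
\[
\chi(g\otimes g')=(\omega g)[t_1U+W]\,(\omega g')[U+t_2W].
\]
Since $t_1^jt_2^j\neq1$, this map is injective in degree $k$ when both blocks are large. Multiplication $\Sym\otimes\Sym\to\Sym$ corresponds to imposing $p_j(\mathsf A)=p_j(\mathsf B)$ for all $j$.

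Only the diagonal entries of the $\sigma_i^{\pm1}$ contribute to $\chi(\Omega_k)$. On $\mathbf e_c\mathbf e_d$ they are as follows:
\[
\begin{array}{c|ccc}
&c<d&c=d&c>d\\\hline
\sigma&v-v^{-1}&-v^{-1}&0\\
\sigma^{-1}&0&-v&v^{-1}-v
\end{array}
\]
So we sum over the sequences that rise weakly up to position $i$ and then fall weakly. Grouping them by their maximum $c$ gives
\[
\sum_{k\geq1}\chi(\Omega_k)z^k=\sum_c\frac{\mathsf A_c\,(G_c-1)}{\mathsf A_c-\mathsf B_c}\prod_{d<c}G_d,\qquad
G_c=\frac{(1+vz\mathsf A_c)(1+v^{-1}z\mathsf B_c)}{(1+v^{-1}z\mathsf A_c)(1+vz\mathsf B_c)} .
\]
Let $G_U$ and $G_W$ be the products of the $G_c$ over the two blocks. The sum telescopes on each block, and it equals
\[
\frac{t_1}{t_1-1}(G_U-1)+\frac1{1-t_2}G_U(G_W-1).
\]

Now impose $p_j(\mathsf A)=p_j(\mathsf B)$. Then $G_UG_W=1$, so the sum is $-\kappa^{-1}(G_U-1)$. Moreover,
\[
p_j(U)=\frac{1-t_2^j}{1-q^{-j}}\,p_j(\mathsf A).
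\]
Under the identification $p_j=(-1)^{j-1}p_j(\mathsf A)$, this gives $G_U=\Exp[-vz\M X]$. Taking the coefficient of $z^k$ proves \eqref{comm}.
\end{proof}

\subsection{The elliptic Hall algebra}\label{ss:EHA}
Put
\[
\zeta(z)=\frac{(1-t_1z)(1-t_2z)}{(1-z)(1-q^{-1}z)}=\Exp[\M z].
\]
For $d\in\Z^n$, let $\mathsf E^d$ be the sum over $S_n$ of the permutations of $z^d\prod_{i<j}\zeta(z_j/z_i)$. These functions span the shuffle algebra $\cE=\bigoplus\cE_n$, whose product is concatenation of the indices $d$. For $B\in\cE_n$, define $(\mathsf E^d,B)$ to be the constant term of
\[
\kappa^{-n}z^{-d}B(z)\prod_{i<j}\zeta(z_j/z_i)^{-1},\qquad\text{expanded in }|z_1|\gg\dots\gg|z_n| .
\]
We use the following results from \cite{BS,SV,Sc,Ne}.
\begin{enumerate}
\item[(E1)] The algebra $\cE$ is presented by its generators $\mathsf E^d$, $d\in\Z$, and two families of relations. The cubic relations are $[[\mathsf E^{d+1},\mathsf E^{d-1}],\mathsf E^d]=0$. The quadratic relations are $\sum c_d\mathsf E^d=0$ whenever $\sum c_dz^d$ is a symmetric Laurent polynomial times
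\[
(z_1-t_1^{-1}z_2)(z_1-t_2^{-1}z_2)(z_1-q^{-1}z_2).
\]
\item[(E2)] The space $\cE_n$ contains all symmetric Laurent polynomials in $z_1,\dots,z_n$.
\item[(E3)] There are homomorphisms $\varphi^\cE_r:\Sym\to\cE$ that satisfy \eqref{comm}, with $\varphi_d^\cE(p_1)=\mathsf E^d$ for $d\in\Z$. Their straight products form a basis of $\cE$.
\item[(E4)] The pairing is well defined and symmetric. For products taken in order of decreasing slope,
\[
\Big(\prod_r\varphi_r^\cE(g_r),\ \prod_r\varphi_r^\cE(g'_r)\Big)=\prod_r\big\langle g_r,\ g_r'[(1-q^{-1})X/\M]\big\rangle .
\]
\end{enumerate}

To compare with \cite{Ne}, take $q_i=t_i^{-1}$ there and multiply the shuffle elements by $\prod_{i\neq j}\zeta(z_i/z_j)$. Then
\[
\varphi^\cE_{b/a}(p_k)=(v^k-v^{-k})(v-v^{-1})^{-ka}u_{ka,kb}.
\]
Statement (E4) is the orthogonality of the convex basis for Green's form. The conventions in the literature differ by an overall scale of the generators and by a factor exponential in $n$. Both are fixed by the direct computation that $\mathsf E^0$ and $\varphi^\cE_{1/2}(p_1)$ have norm $\kappa^{-1}$.

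For $g\in\Sym$, the function $D_{d_1}\cdots D_{d_n}g$ is the constant term of
\[
z^{-d}\,\Exp\big[X\textstyle\sum z_i\big]\,g\big[X-\M\sum z_i^{-1}\big]\displaystyle\prod_{i<j}\zeta(z_j/z_i)^{-1}.
\]
By (E2) and (E4), the assignment $\mathsf E^d\mapsto\kappa^{-1}D_d$ is therefore an action of $\cE$ on $\Sym$. It satisfies
\begin{equation}\label{vacuum}
B\cdot1=\big(B,\Exp[X\textstyle\sum z_i]\big).
\end{equation}
Comparing \eqref{theta} with \eqref{comm} shows that, for $g$ of degree $k$,
\begin{equation}\label{acts}
\varphi^\cE_{b/a}\big(g[\M X/(1-q^{-1})]\big)\quad\text{acts as}\quad v^{k-ka}\,\Theta_{a,b}(g).
\end{equation}

\begin{Prop}\label{iota}
There is a homomorphism $\iota:\cE\to\cC$ with $\iota\varphi_r^\cE=\varphi_r$ for all $r$. It sends a symmetric Laurent polynomial $g(z_1,\dots,z_n)$ to the spherical function with Satake transform $g$.
\end{Prop}

\begin{proof}
We check the relations in (E1) for the elements $E_d$. By \eqref{comm}, the commutator $[E_{d+1},E_{d-1}]$ lies in the commutative ring $\varphi_d(\Sym)$. This gives the cubic relations.

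For $\by=(1,1)$ and $\bz=(1,-1)$, formula \eqref{comm} reads
\[
Z_1Z_2^{-1}-Z_2Z_1^{-1}=(q-1)\big((1+t_1)(1+t_2)e_1-1-q^{-1}\big)\qquad\text{in }\cC_2 .
\]
Modulo commutators with $H_2^f$, we have $Z_1\equiv\sigma_1\rho$ and $Z_2\equiv\sigma_1^{-1}\rho$. Hence $(q-1)(Z_1+Z_2)e_1\equiv qZ_1-Z_2$. Multiplying the displayed identity by the central element $Z_1Z_2(Z_1+Z_2)$ gives
\[
(Z_1-t_1^{-1}Z_2)(Z_1-t_2^{-1}Z_2)(Z_1-q^{-1}Z_2)=0\qquad\text{in }\cC_2 .
\]
The remaining quadratic relations follow by acting with the centre.

So $\iota$ exists. It is linear over the symmetric Laurent polynomials, which act on $\cC_n$ through the centre of $H_n$. Since \eqref{comm} holds in both algebras, induction on $ka$ gives $\iota\varphi_{b/a}^\cE(p_k)=\varphi_{b/a}(p_k)$.

It remains to show that the constant function $1_n\in\cE_n$ equals $\varphi_0^\cE(h_n)$. Indeed, $\iota(g)$ is then $g(Z)$ times the spherical idempotent.

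We have $D_0\cdot1=1$, $D_0p_1=(1-\M)p_1$ and $D_{-1}p_1=-\M$. By \eqref{theta} and induction, $\Theta_{j,-1}(p_1)p_1=-\M$ for all $j\ge1$. The elementary pair $(1,1),(k-1,-1)$ now gives $\Theta_{1,0}(h_k[(1-q)X])\cdot1=1-q$. Hence
\[
\Theta_{1,0}(g)\cdot1=g[1]=\langle g,h_n\rangle\qquad\text{for $g$ of degree $n$}.
\]
A straight product of degree zero that involves a non-zero slope kills $1$, because its last factor lowers the degree. By \eqref{vacuum}, \eqref{acts} and (E4), the elements $1_n$ and $\varphi^\cE_0(h_n)$ have the same pairing with every straight product. So they are equal.
\end{proof}

\section{Proof of Proposition \ref{recursion}}

\subsection{Equal characteristic}
Let $A=\F_q[[x,y]]$, and exclude finitely many $q$, depending on $(n,m)$. Here the two parameters play symmetric roles, and we first compute $\Psi(R,y)$.

The coefficient of $X^\alpha$ in $\Fl(M/yM)$ counts the chains of $\F_q[[x]]$-lattices from $M$ to $yM$ with colengths $\alpha_1,\alpha_2,\dots$. Such lattices are automatically stable under $y$. As a function of $(M,yM)$, this count is a push-forward along the contraction map $(g_1,g_2,\dots)\mapsto g_1g_2\cdots$. The function pushed forward is the characteristic function of the integral matrices with $\val\det g_j=\alpha_j$.

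The count is thus a spherical function. Its Satake transform is $v^{m(n-1)}h_\alpha(z)$; see \cite[\S3.3]{Les} or \cite[V.4]{Mac}. By Proposition \ref{iota},
\[
\Psi(R,y)=v^{m(n-1)}\,\tau_R\,\iota\big(\Exp[X\textstyle\sum z_i]\big).
\]
Only the part of degree $m$ contributes.

By Lemma \ref{straight}, (E3) and (E4), the functional $\tau_R\iota$ is the pairing with
\[
v^{-\ell}t^\delta\prod_r\varphi_r^\cE\big(\Psi_r[\M X/(1-q^{-1})]\big),
\]
where the slopes decrease from left to right. By \eqref{vacuum} and \eqref{acts},
\[
\Psi(R,y)=v^{m(n-1)-\ell+\sum(k_r-n_r)}\;t^\delta\prod_{r=b/a}\Theta_{a,b}(\Psi_r)\cdot1 .
\]
By \eqref{delta} and \eqref{ell}, the exponent of $v$ is $2\delta$.

Exchanging $x$ and $y$ inverts the slopes and leaves each $\Psi_r$ unchanged. This proves Proposition \ref{recursion} in the present case.

\subsection{A basis of the positive part}
In mixed characteristic the parameters cannot be exchanged. The next lemma replaces that step.

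\begin{Lem}\label{basis}
The straight elements with non-negative slopes form a basis of $\cC^+_{n,m}$.
\end{Lem}

\begin{proof}
They are independent by Lemma \ref{test}. Their number is the number of multisets of vectors in $\Z_{\geq1}\times\Z_{\geq0}$ with sum $(n,m)$. By semicontinuity, it suffices to bound $\dim\cC^+_{n,m}$ by this number at $v=1$.

Write $w(i)=\pi(i)+n\lambda_i$, with $\pi\in S_n$ and $\lambda_i\geq0$. Follow each cycle of $\pi$, recording a letter $\mathsf U$ at each index $i$ and then $\mathsf V^{\lambda_i}$. This identifies the $S_n$-conjugacy classes of such $w$ with products of cyclic words that contain $\mathsf U$.

Conjugation by $\rho$ replaces $\mathsf V\mathsf U$ by $\mathsf U\mathsf V$ at one index. So the relations become \eqref{rankone}, now with $\mathsf C=\mathsf U\mathsf V-t_1\mathsf V\mathsf U$. We must show that, modulo products, the words of a given bidegree $(n,m)$ span at most a line. This is clear for $m=0$, so let $m\geq1$.

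Modulo products, the word $W$ in $\tr(\mathsf CW)$ can be reordered at the cost of a power of $t_1$. So each such trace is a multiple of $c=\tr(\mathsf C\mathsf U^{n-1}\mathsf V^{m-1})$. Every word is then a combination of $c$ and $\tr(\mathsf U^n\mathsf V^m)$. Moving one letter $\mathsf V$ once around the cycle shows that $(1-t_1^n)\tr(\mathsf U^n\mathsf V^m)$ is a multiple of $c$. Hence $c$ spans.
\end{proof}

\subsection{The general case}
Let $R$ be any planar order, and let $\alpha$ be a composition of $n$. Take the sum of the $T_w\in H^+_{n,m}$ for which $w$ preserves each of the sets $\Z_{>\alpha_1+\dots+\alpha_j}$. Divide it by the number of complete flags that refine a flag of type $\alpha$. The value of $\tau_R$ on this element is $\langle\Psi(R,x),h_\alpha\rangle$.

Expand the element in the basis of Lemma \ref{basis}, and apply Lemma \ref{straight}. For all but finitely many $q$, this expresses $\Psi(R,x)$ as a multilinear function of the $\Psi_r$. The coefficients of this function lie in $\mathbb Q(v,t)$ and depend only on the polygon, not on $A$.

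By the equal characteristic case and Lemma \ref{test}, this multilinear function agrees with the one in Proposition \ref{recursion} for infinitely many $q$. So the two agree identically. The proposition therefore holds for every $A$, for all but finitely many $q$ depending on the polygon.

Unramified base change does not alter the polygon. After clearing denominators, \S\ref{ss:enlarge} removes the restriction on $q$. This proves Proposition \ref{recursion}, and with it Theorem \ref{germs}.\qed

\end{document}
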